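\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[top=2.25cm,bottom=2.25cm,left=2.6cm,right=2.6cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\gr}{graph}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}

\theoremstyle{definition}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{claim}[theo]{Claim}
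\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\title{\textbf{The joint spectrum of all the Diophantine exponents of a linear subspace}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Schmidt's theory of approximation by rational subspaces attaches $d(n-d)$ exponents to a $d$-dimensional subspace of $\R^n$, one for each dimension and each angle. We show that the joint spectrum of their inverses contains an explicit convex polytope of full dimension. For every point of this polytope we compute the Hausdorff dimension of the set of subspaces that realize it. Above explicit thresholds the polytope is the whole spectrum. For lines this is Roy's theorem, and for planes of $\R^4$ it determines the spectrum outside a bounded set. It also follows that every smooth relation between the exponents fails on a set of full Hausdorff dimension.
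\end{abstract}

\section{Introduction}

The irrationality exponent of a real number records how fast this number can be approached by fractions. Schmidt \cite{Schmidt} widened the question in 1967: the number becomes a linear subspace of $\R^n$, and the fractions become rational subspaces of a given dimension. We begin with the objects of his theory, in the notation of Joseph \cite{Joseph} and Guillot \cite{Guillot}.

Fix $n\geq 2$ and $d\in\llbracket 1,n-1\rrbracket$. Let $\RR_n(e)$ be the set of $e$-dimensional subspaces of $\R^n$ spanned by vectors of $\Q^n$. The height $H(B)$ of $B\in\RR_n(e)$ is the covolume of $B\cap\Z^n$ in $B$. The sines of the principal angles between two subspaces $A$ and $B$ are the numbers
\begin{equation}\label{eq_minmax}
\omega_i(A,B)=\min_{\substack{U\subset A\\ \dim U=i}}\ \max_{\substack{x\in U\\ \|x\|=1}}\dist(x,B),\qquad 1\leq i\leq\min(\dim A,\dim B).
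\end{equation}
They are symmetric in $A$ and $B$. If $\dim A=d$ and $\dim B=e$, the first $\max(0,d+e-n)$ of them always vanish, and the following ones are written $\psi_1(A,B)\leq\psi_2(A,B)\leq\cdots$. One calls $A$ $(e,j)$-irrational when $\psi_j(A,B)\neq0$ for every $B\in\RR_n(e)$. We write $\II$ for the set of $d$-dimensional subspaces that are $(e,j)$-irrational for all $(e,j)$.

\begin{defi}
For $A\in\II$, the exponent $\mu_n(A|e)_j\in(0,+\infty]$ is the least upper bound of the numbers $\mu$ for which $\psi_j(A,B)\leq H(B)^{-\mu}$ has infinitely many solutions $B\in\RR_n(e)$.
\end{defi}

There are $d(n-d)$ such exponents. The set of values that they take simultaneously is their joint spectrum. For lines it was found by Roy \cite{Roy}, who proved that the inequalities of Schmidt \cite{Schmidt} and Laurent \cite{Laurent} are the only constraints.

\begin{theo}[Roy 2016]\label{theo_roy}
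For $d=1$, the values of $(\mu_n(\cdot|e)_1)_{1\leq e\leq n-1}$ on $\II$ are the tuples $(\mu_1,\ldots,\mu_{n-1})\in[1,+\infty]^{n-1}$ with $\mu_1\geq\frac{n}{n-1}$ and
$$\frac{e\mu_e}{\mu_e+e-1}\leq\mu_{e-1}\leq\frac{(n-e)\mu_e}{n-e+1}\qquad(2\leq e\leq n-1).$$
\end{theo}

For general $d$, de Saxc\'e \cite{Saxce} showed that a single exponent of the last angle has spectrum $[\frac{n}{\min(d,e)(n-\max(d,e))},+\infty]$. He also developed the metric theory of this angle, which Pfitscher and Yu \cite{PY} have since made quantitative. The work closest to ours is that of Guillot. Call a family of exponents smoothly independent if its finite values are not contained in the zero set of a submersion. Guillot \cite[Theorems 1.4--1.6]{Guillot} proved this property for three families of $n-d$ exponents. One concerns the first angle; the other two concern the last angle and require that $d$ divide $n$. Further points of the spectrum are constructed in \cite{Guillot_last}, and the algebraic independence of all the exponents is conjectured in \cite[\S1.4.1]{Guillot_these}.

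\bigskip
Our aim is to extend Theorem~\ref{theo_roy} itself to every $d$, for all dimensions and all angles at once. The statements become simpler after a change of indices. Put $c=n-d$, $\VV=\llbracket1,d\rrbracket\times\llbracket1,c\rrbracket$, and
$$e(a,b)=c+a-b,\qquad f(a,b)=n-e(a,b)=d-a+b.$$
For $A\in\II$ and $(a,b)\in\VV$, set
$$\mu_{a,b}(A)=\mu_n(A\,|\,e(a,b))_{\min(a,b)},\qquad\lambda_{a,b}(A)=1/\mu_{a,b}(A).$$
Each exponent appears exactly once in this list. The exponent $\mu_{a,b}$ is the one attached to $\omega_a(A,B)$ with $\dim B=e(a,b)$. It measures how close $B$ can come to a position where $A\cap B$ has dimension $a$ and $A+B$ has codimension $b$. The last angle corresponds to $a=d$ or $b=c$. We study the set
$$\Sigma=\{\lambda(A):A\in\II\}\subset[0,+\infty)^{\VV}.$$

Every family $\lambda\in[0,+\infty)^\VV$ is extended to $\llbracket0,d\rrbracket\times\llbracket0,c\rrbracket$ by $\lambda_{a,b}=0$ when $ab=0$. For two points $(a,b)$ and $(a',b')$ of this larger rectangle, write $e=e(a,b)$, $f=f(a,b)$, $e'=e(a',b')$, $f'=f(a',b')$. We consider the inequalities
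\begin{align}
e\,\lambda_{a',b'}&\leq e'\lambda_{a,b}+a'(b'-b)&&\text{for }a'\leq a,\ b'\geq b,\tag{D}\label{D}\\
f\,\lambda_{a',b'}&\leq f'\lambda_{a,b}+b'(a'-a)&&\text{for }a'\geq a,\ b'\leq b.\tag{U}\label{U}
\end{align}
They are trivial when $a'b'=0$. We call them \emph{elementary} when $|a-a'|+|b-b'|=1$.

\begin{theo}\label{theo_spectrum}
Let $\lambda\in[0,1]^\VV$, and assume that
\begin{equation}\label{eq_threshold}
\lambda_{a,b}\leq\frac{\min(a,b)}{n+1-\max(a,b)}\qquad\text{whenever }a<d\text{ and }b<c.
\end{equation}
Then $\lambda\in\Sigma$ if and only if $\lambda$ satisfies the elementary inequalities.
\end{theo}

For $d=1$, condition \eqref{eq_threshold} is empty and all exponents exceed $1$, so we obtain a new proof of Theorem~\ref{theo_roy}. Here are two other special cases. In the first, the only assumption is on the exponent $\mu_{d,c}$, which measures approximation of $A$ by rational points of its own Grassmannian.

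\begin{cor}\label{cor_cone}
Let $(\mu_{a,b})\in(0,+\infty]^\VV$ with $\mu_{d,c}\geq n/\min(d,n-d)$. This is the family of exponents of some $A\in\II$ if and only if, for all $(a,b)\in\VV$ and with $e=e(a,b)$,
$$\mu_{a-1,b}\geq\frac{e}{e-1}\,\mu_{a,b}\quad\text{if }a\geq2,\qquad\qquad\mu_{a,b-1}\geq\frac{n-e}{n-e-1}\,\mu_{a,b}\quad\text{if }b\geq2.$$
\end{cor}

\begin{cor}\label{cor_planes}
Let $n=4$ and $d=2$. The exponents $\mu_1=\mu_4(A|1)_1$, $\mu_2=\mu_4(A|2)_2$, $\mu_3=\mu_4(A|3)_1$ and $\nu=\mu_4(A|2)_1$ of any $A\in\II$ satisfy
$$\frac{3\mu_i}{2\mu_i+2}\leq\mu_2\leq\frac{\mu_i}{2}\leq\frac{\nu}{3}\qquad\text{for }i=1\text{ and }i=3.$$
Conversely, every solution in $(0,+\infty]^4$ with $\nu\geq4$ comes from some $A\in\II$.
\end{cor}

If $\nu<4$, all four exponents are less than $4$. So the spectrum of planes of $\R^4$ is determined outside a bounded set.

We also obtain independence in the following strong form. It contains the three independence theorems of \cite{Guillot}, with no condition on $d$ and $n$.

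\begin{theo}\label{theo_indep}
Let $\mathcal Z\subset\R^\VV$ be nowhere dense. The subspaces $A\in\II$ such that $(\mu_{a,b}(A))\in\R^\VV\setminus\mathcal Z$ form a set of full Hausdorff dimension $d(n-d)$. In particular, the $d(n-d)$ exponents are smoothly and algebraically independent.
\end{theo}

These results rest on the following construction, which needs no threshold. Let $\PP$ be the set of $\lambda\in[0,+\infty)^\VV$ that satisfy all the inequalities \eqref{D} and \eqref{U}.

\begin{theo}\label{theo_main}
We have $\PP\subset\Sigma$. More precisely, for every $\lambda\in\PP$, the set $\{A\in\II:\lambda(A)=\lambda\}$ meets each non-empty open subset of the Grassmannian in a non-empty set of Hausdorff dimension
$$d(n-d)-\max_{(a,b)\in\VV}\,(ab-n\lambda_{a,b}).$$
\end{theo}

Inequality \eqref{D} from the point $(d,0)$ shows that every $\lambda\in\PP$ satisfies
\begin{equation}\label{eq_generic}
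n\lambda_{a,b}\leq ab.
\end{equation}
So $\PP$ is a convex polytope. We shall see that it has non-empty interior and contains the point $(ab/n)$. The numbers $n/(ab)$ are the critical exponents in the Borel--Cantelli lemma. Thus the construction is not limited to large exponents.

We do not determine $\Sigma$ entirely. That would give the least value of each exponent, which is the problem originally posed by Schmidt. The two simplest candidates for a complete description are both wrong. First, $\Sigma\neq\PP$ in general, because Joseph \cite{Joseph} found a plane of $\R^4$ with $\nu=3$. Second, Theorem~\ref{theo_spectrum} becomes false if \eqref{eq_threshold} is removed, as we prove in Proposition~\ref{prop_counter}.

\bigskip
The constructions of \cite{Guillot} use lacunary series, and that of \cite{Roy} uses parametric geometry of numbers. Ours is probabilistic. We choose a random lattice having one rational subspace $B$ close to $A$, and we show that $B$ rarely forces another approximation $C$ that is better than prescribed. To do this we pass from $B$ down to $B\cap C$ and then up to $C$, or dually through $B+C$. These two steps produce \eqref{D} and \eqref{U}. The expected number of subspaces $C$ can be dominated by rare events, so we estimate a moment of order less than one.

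Section~\ref{sect_tools} gathers estimates on angles and random subspaces. In section~\ref{sect_ineq} we prove that the elementary inequalities are necessary. The random lattice is studied in section~\ref{sect_random}, and Theorem~\ref{theo_main} is proved in section~\ref{sect_main}. The other statements are deduced in section~\ref{sect_indep}.

\section{Tools}\label{sect_tools}

In this section and the next, the constants implied by $\ll$, $\asymp$ and $O$ depend only on $n$, unless another dependence is indicated. The orthogonal projection onto a subspace $V$ is written $p_V$.

\subsection{Angles and heights}

Let $G=\SL_n(\R)$, $\Gamma=\SL_n(\Z)$ and $D=\dim G$. Haar measure on $G$ is written $dx$ or $|\cdot|$, and is normalized so that $G/\Gamma$ has mass $1$. We give $G$ the right-invariant Riemannian metric defined by the Hilbert--Schmidt norm. Let $W_\rho$ be the closed ball of radius $\rho$ about the identity. It is stable under inversion and under $x\mapsto x^*=(x^\intercal)^{-1}$, and $|W_\rho|\asymp\rho^D$ for $\rho\leq1$.

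We agree that $\omega_i(A,B)=0$ for $i\leq0$, and that $\omega_i(A,B)=1$ for $i>\min(\dim A,\dim B)$. A linear map on a Euclidean space of dimension $N$ has $N$ singular values, which we list in increasing order. By \eqref{eq_minmax}, those of $p_{B^\perp}:A\to B^\perp$ are the $\omega_i(A,B)$ with $1\leq i\leq\dim A$. Passing to the adjoint gives
\begin{equation}\label{eq_dual}
\omega_a(A,B)=\omega_b(A^\perp,B^\perp)\qquad\text{if }\dim A=d,\ \dim B=e(a,b).
\end{equation}
The following facts are also immediate from \eqref{eq_minmax}:
\begin{align}
\omega_{i-s}(A,V)&\leq\omega_i(A,B)&&\text{if $V\subset B$ has codimension $s$},\label{eq_interlace}\\
\omega_i(xA,xB)&\asymp\omega_i(A,B)&&\text{for $x$ in a fixed compact subset of $G$},\label{eq_compact}\\
|\omega_i(A,wB)-\omega_i(A,B)|&\ll\rho&&\text{for }w\in W_\rho,\ \rho\leq1.\label{eq_lip}
\end{align}

For $x\in G$ and a rational subspace $C$, let $H_x(C)$ be the covolume of $x(C\cap\Z^n)$. The zero subspace has height $1$. We have $H_{yx}(C)\asymp H_x(C)$ for $y$ in a fixed compact set. Duality of lattices gives $(xC)^\perp=x^*C^\perp$ and $H_{x^*}(C^\perp)=H_x(C)$. Together with \eqref{eq_dual}, this shows that $\lambda_{a,b}(A)=\lambda_{b,a}(A^\perp)$. This symmetry exchanges $d$ with $c$, and \eqref{D} with \eqref{U}.

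For $A\in\II$, the number $\lambda_{a,b}(A)$ is the infimum of those $\ell>0$ for which the system
\begin{equation}\label{eq_system}
C\in\RR_n(e(a,b)),\qquad H(C)\leq\eta^{-\ell},\qquad\omega_a(A,C)\leq\eta
\end{equation}
is solvable for some arbitrarily small values of $\eta$. Indeed, $\omega_a(A,C)$ never vanishes, so infinitely many different $C$ must occur. Constant factors in \eqref{eq_system} do not change the infimum.

\begin{lem}[Schmidt]\label{lem_count}
Let $1\leq m\leq n$ and $Y>0$. The number of subgroups $\Lambda\subset\Z^m$ whose covolume $\det\Lambda$ in $\Span(\Lambda)$ is at most $Y$ is $O(Y^m)$. In particular, $\R^m$ has $O(Y^m)$ rational subspaces of height at most $Y$.
\end{lem}

For ranks between $1$ and $m-1$ this follows from the asymptotic formulas of \cite{Schmidt68}. For rank $m$, the Hermite normal form gives the count $\sum_{q_1\cdots q_m\leq Y}q_2q_3^2\cdots q_m^{m-1}\leq\zeta(2)\cdots\zeta(m)Y^m$.

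\subsection{Random subspaces}

We bound the probability of a small angle in three situations. The first two use the following remark.

\begin{claim}\label{claim_columns}
Let $M$ be a matrix with $N$ columns, and suppose that $k$ of its singular values are at most $\eta$. Then $M$ has $k$ columns each of which lies within $\sqrt N\eta$ of the span of the remaining $N-k$ columns.
\end{claim}

\begin{proof}
There is a $k$-dimensional subspace $U\subset\R^N$ on which $\|Mx\|\leq\eta\|x\|$. Let $J$ index a Pl\"ucker coordinate of $U$ of largest absolute value. By Cramer's rule, for each $j\in J$ the space $U$ contains a vector $\mathbf e_j+\sum_{i\notin J}t_{i}\mathbf e_i$ with $|t_i|\leq1$. Apply $M$ to these vectors.
\end{proof}

\begin{lem}\label{lem_tube}
Let $(a,b)\in\VV$, $\dim A=d$, $\dim C=e(a,b)$, $\eta>0$ and $0<\rho\leq1$. If $w$ is uniformly distributed in $W_\rho$, then
$$\Prob(\omega_a(A,wC)\leq\eta)\ll(\eta/\rho)^{ab}.$$
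\end{lem}

\begin{proof}
Let $w'$ be the product of $w^{-1}$ and an independent scalar uniform in $[1,1+\rho]$. This matrix lies within $O(\rho)$ of the identity, and its law has density $O(\rho^{-n^2})$. Let $x_1,\ldots,x_d$ be an orthonormal basis of $A$. The event implies that the matrix with columns $p_{C^\perp}(w'x_j)$ has $a$ singular values that are $O(\eta)$.

To bound the probability of this last event, we may assume, losing a constant factor, that the $w'x_j$ are independent and uniform in balls of radius $\asymp\rho$. By Claim~\ref{claim_columns}, some $a$ of these vectors lie within $O(\eta)$ of the space spanned by $C$ and the other $d-a$. That space has codimension at least $b$. Once the other vectors are fixed, each of the $a$ vectors does so with probability $O((\eta/\rho)^b)$.
\end{proof}

A uniform $k$-dimensional subspace of a Euclidean space can be obtained as the span of independent standard Gaussian vectors $\xi_1,\ldots,\xi_k$. The event
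\begin{equation}\label{eq_small}
\|\xi_1\|^2+\cdots+\|\xi_k\|^2\leq1
\end{equation}
has probability $\gg1$. It is invariant under rotations, hence independent of the span. When we bound the probability of a property of the span, we may therefore intersect with \eqref{eq_small}.

\begin{lem}\label{lem_up}
Let $(a,b)\in\VV$, $\dim A=d$ and $\dim V\leq e(a,b)$. Let $C$ be uniform among the subspaces of dimension $e(a,b)$ that contain $V$. For $\eta>0$,
$$\Prob(\omega_a(A,C)\leq\eta)\ll\prod_{i=1}^a\left(\frac{\eta}{\max(\eta,\omega_i(A,V))}\right)^{b}.$$
\end{lem}

\begin{proof}
Write $C^\perp=\Span(\xi_1,\ldots,\xi_f)$, where $f=f(a,b)$ and the $\xi_j$ are standard Gaussian vectors of $V^\perp$. If $\omega_a(A,C)\leq\eta$ and \eqref{eq_small} holds, then by \eqref{eq_dual} the matrix with columns $p_A\xi_j$ has $b$ singular values at most $\eta$. By Claim~\ref{claim_columns}, some $b$ columns lie within $O(\eta)$ of the span of the other $f-b=d-a$.

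Fix these $d-a$ columns, and choose an $a$-dimensional subspace $U\subset A$ orthogonal to them. For each remaining $j$, the vector $p_U\xi_j$ is Gaussian, and its covariance is the restriction to $U$ of the form $x\mapsto\dist(x,V)^2$. By \eqref{eq_minmax}, the $i$-th eigenvalue of this restriction is at least $\omega_i(A,V)^2$. So $\|p_U\xi_j\|\ll\eta$ has probability $\ll\prod_{i\leq a}\eta/\max(\eta,\omega_i(A,V))$. These $b$ events are independent.
\end{proof}

The next two lemmas are classical consequences of the formulas for the density of a Wishart matrix and of its eigenvalues \cite[\S3.2]{Muirhead}. We recall these formulas where they are used.

\begin{lem}\label{lem_down}
Let $A_1\subset\R^e$ have dimension $a$, and let $V$ be a uniform subspace of codimension $r$ in $\R^e$. Put $\kappa(i)=i\max(0,i+r-a)$. For all $\delta_1,\ldots,\delta_a\in(0,1]$,
$$\Prob\big(\omega_i(A_1,V)\leq\delta_i\text{ for }1\leq i\leq a\big)\ll\prod_{i=1}^a\delta_i^{\kappa(i)-\kappa(i-1)}.$$
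\end{lem}

\begin{proof}
We may assume $r\geq1$. Write $V^\perp=\Span(\xi_1,\ldots,\xi_r)$. Let $\sigma_1\leq\cdots\leq\sigma_a$ be the singular values of the map $A_1\to\R^r$, $x\mapsto(x\cdot\xi_j)_j$. Under \eqref{eq_small} we have $\sigma_i\leq\omega_i(A_1,V)$. This map is given by a standard Gaussian $r\times a$ matrix. So, with $q=\max(0,a-r)$, the joint density of $\sigma_{q+1},\ldots,\sigma_a$ is proportional to
$$\prod_{i>q}\sigma_i^{|r-a|}\exp(-\sigma_i^2/2)\prod_{q<i<j}(\sigma_j^2-\sigma_i^2)\leq\prod_{i>q}\sigma_i^{2i-2+r-a}.$$
Integrate over $\sigma_i\leq\delta_i$. The result follows because $\kappa(i)-\kappa(i-1)$ equals $2i-1+r-a$ for $i>q$, and $0$ for $i\leq q$.
\end{proof}

For a linear map $T$ between Euclidean spaces, put $J(T)=\det(I+T^\intercal T)^{1/2}$. This is the factor by which $y\mapsto(Ty,y)$ multiplies volumes.

\begin{lem}\label{lem_graph}
Let $0\leq s\leq f$. A uniform $s$-dimensional subspace of $\R^r\times\R^f$ is almost surely the graph of a linear map $T:F\to\R^r$, with $F\subset\R^f$ of dimension $s$. Its law is a constant multiple of $J(T)^{-(r+f)}\,dT\,dF$, where $dF$ is the uniform law and $dT$ is Lebesgue measure on $\Hom(F,\R^r)$.
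\end{lem}

\begin{proof}
Assume $rs>0$, the other cases being clear. Take the span of the columns of a Gaussian matrix with blocks $M_1$ and $M_2$, of sizes $r\times s$ and $f\times s$. Then $F$ is the image of $M_2$, which is uniform, and $T=M_1M_2^{-1}$. Given $F$, the operator $S=M_2M_2^\intercal$ on $F$ has the Wishart density, proportional to $(\det S)^{(f-s-1)/2}\exp(-\frac12\tr S)$. Given $M_2$, the density of $T$ is proportional to $(\det S)^{r/2}\exp(-\frac12\tr(TST^\intercal))$. The integral of the product over $S$ is a constant times $\det(I+T^\intercal T)^{-(r+f)/2}$.
\end{proof}

\section{Inequalities between the exponents}\label{sect_ineq}

The first result of this section is a form of Schmidt's going-up and going-down theorems \cite[Theorems 9 and 10]{Schmidt}. We include a proof that covers all our indices. It uses the following observation.

\begin{claim}\label{claim_product}
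Let $A\in\II$, $(a,b)\in\VV$ and $0<\ell<1$. Suppose that for some arbitrarily small values of $\eta$ there is $C\in\RR_n(e(a,b))$ with $H(C)\ll\eta^{-\ell}$ and $H(C)\,\omega_a(A,C)\ll\eta^{1-\ell}$. Then $\lambda_{a,b}(A)\leq\ell$.
\end{claim}

\begin{proof}
The positive numbers $\omega_a(A,C)$ tend to $0$, so infinitely many $C$ occur. Since $\eta\ll H(C)^{-1/\ell}$, they satisfy $\omega_a(A,C)\ll H(C)^{-1/\ell}$.
\end{proof}

\begin{prop}\label{prop_necessary}
Let $A\in\II$. Then $\lambda(A)$ satisfies the elementary inequalities that have no constant term. If $\lambda(A)\in[0,1]^\VV$, it satisfies all the elementary inequalities.
\end{prop}

\begin{proof}
By duality it is enough to treat \eqref{D}, with $(a',b')\in\VV$. Let $\ell>\lambda_{a,b}(A)$. For some arbitrarily small values of $\eta$, there is $B\in\RR_n(e)$ with $H(B)\leq\eta^{-\ell}$ and $\omega_a(A,B)\leq\eta$. This also holds for $b=0$, since $\omega_a(A,B)$ is then zero for every $B$. Let $\Lambda\subset B$ be the dual lattice of $B\cap\Z^n$; its covolume is $1/H(B)$. For non-zero $y\in\Lambda$, the subspace $C=B\cap y^\perp$ is rational of dimension $e-1$, and $H(C)\leq H(B)\|y\|$.

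\medskip
\noindent\textbullet\ \underline{First case: $(a',b')=(a-1,b)$.} Minkowski's theorem gives $y$ with $\|y\|\ll H(B)^{-1/e}$. Then $H(C)\ll\eta^{-\ell(e-1)/e}$, and $\omega_{a-1}(A,C)\leq\eta$ by \eqref{eq_interlace}. So $e\lambda_{a-1,b}(A)\leq(e-1)\ell$.

\medskip
\noindent\textbullet\ \underline{Second case: $(a',b')=(a,b+1)$.} Put $\ell'=((e-1)\ell+a)/e$. We must show that $\lambda_{a,b+1}(A)\leq\ell'$. Since $\lambda_{a,b+1}(A)\leq1$ by assumption, we may suppose that $\ell'<1$. Let $U\subset A$ attain the minimum in \eqref{eq_minmax} for $\omega_a(A,B)$. Minkowski's theorem gives a non-zero $y\in\Lambda$ with $\|y\|\leq Y$ and $\|p_Uy\|\leq\eta Y$, where $Y^e\eta^a\asymp1/H(B)$. Then $H(C)\leq H(B)Y\ll\eta^{-\ell'}$. Every unit vector $x\in U$ satisfies
$$\dist(x,C)\leq\dist(x,B)+|x\cdot y|/\|y\|\leq2\eta Y/\|y\|.$$
Hence $H(C)\omega_a(A,C)\ll\eta^{1-\ell'}$, and Claim~\ref{claim_product} applies.
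\end{proof}

We now show that some threshold is needed in Theorem~\ref{theo_spectrum}.

\begin{prop}\label{prop_counter}
Let $n=6$ and $d=3$. If $A\in\II$ and $\lambda_{3,1}(A)=0$, then $\lambda_{1,2}(A)\leq\frac14$. Consequently the family
$$(\lambda_{a,b})=\frac1{15}\begin{pmatrix}0&4&5\\0&6&10\\0&8&15\end{pmatrix},$$
with rows indexed by $a$, is not in $\Sigma$, although it lies in $[0,1]^\VV$ and satisfies every elementary inequality.
\end{prop}

\begin{proof}
The elementary inequalities are checked by substitution, and $\frac4{15}>\frac14$. It remains to prove the first assertion.

Let $0<\ell<\frac34$. For some arbitrarily small values of $\eta$, there is $B\in\RR_6(5)$ with $H(B)\leq\eta^{-\ell}$ and $\omega_3(A,B)\leq\eta$. The space $A'=p_B(A)$ has dimension $3$, and its unit vectors lie within $O(\eta)$ of $A$. Choose a primitive vector $x\in B\cap\Z^6$ with $\|x\|\ll H(B)$, and a hyperplane $F$ of $B$ containing $A'$ and $x$.

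The projection of $B\cap\Z^6$ onto $x^\perp$ has rank $4$ and covolume $H(B)/\|x\|$. By Minkowski's theorem there is $y\in B\cap\Z^6$, with projection $\bar y$, such that
$$0<\|\bar y\|\leq Y,\qquad\dist(y,F)\leq\eta Y,\qquad\text{where }Y^4\eta\asymp H(B)/\|x\|.$$
The plane $C=\Span(x,y)$ satisfies $H(C)\leq\|x\|\|\bar y\|\leq\|x\|Y\ll\eta^{-\ell-1/4}$. If $x\in A'$, then $\omega_1(A',C)=0$. Otherwise $F=A'\oplus\R x$, so some vector $y+tx$ lies within $\eta Y$ of $A'$, and its norm is at least $\|\bar y\|$. In both cases $\omega_1(A,C)\ll\eta Y/\|\bar y\|$. Claim~\ref{claim_product} gives $\lambda_{1,2}(A)\leq\ell+\frac14$, and we let $\ell$ tend to $0$.
\end{proof}

This family violates only one of the conditions \eqref{eq_threshold}, namely $\lambda_{1,2}\leq\frac15$.

\section{Construction of a random lattice with one good approximation}\label{sect_random}

In this section and the next, we fix $\lambda\in\PP$ and a subspace $A_0$ of dimension $d$. We keep $A_0$ still and move the lattice. For $x\in G$, $(a,b)\in\VV$ and $Q,\eta>0$, put
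$$N_{a,b}(x;Q,\eta)=\#\{C\in\RR_n(e(a,b)):H_x(C)\leq Q,\ \omega_a(A_0,xC)\leq\eta\}.$$
This number depends only on $x\Gamma$. Let $0<\rho\leq1$ and $\eta_*=\max(\eta,\rho)$. By \eqref{eq_lip}, there is a constant $K_1\geq1$ such that, for $w\in W_\rho$, every $C$ counted by $N_{a,b}(wx;Q,\eta)$ is counted by $N_{a,b}(x;K_1Q,K_1\eta_*)$. Lemma~\ref{lem_tube} then gives
\begin{equation}\label{eq_smooth}
\frac1{|W_\rho|}\int_{W_\rho}N_{a,b}(wx;Q,\eta)\,dw\ll(\eta/\eta_*)^{ab}\,N_{a,b}(x;K_1Q,K_1\eta_*).
\end{equation}

\subsection{Definition and distribution of the lattice}

Fix $(a,b)\in\VV$, and let $e=e(a,b)$, $f=f(a,b)$ and $B=\R^e\times\{0\}$. The set
$$\MM=\{g\in G:\dim(A_0\cap gB)=a\}$$
is a non-empty submanifold of codimension $a(n-d-e+a)=ab$. It is stable under right multiplication by $\SO(e)\times\SO(f)$. Choose a non-empty, relatively compact open subset of $\MM$ that is also stable under this group, and let $m$ be its normalized Riemannian volume. Every ball of radius $\rho$ has $m$-measure $O(\rho^{D-ab})$. From now on, implied constants may depend on $\lambda$ and $m$, but never on the parameters $\eps$, $Q$, $\eta$, $\rho$.

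For $0<\eps\leq\frac13$, put
$$h=\eps^{-\lambda_{a,b}}\log(1/\eps),\qquad t_h=\begin{pmatrix}h^{1/e}I_e&0\\0&h^{-1/f}I_f\end{pmatrix},\qquad u_X=\begin{pmatrix}I_e&X\\0&I_f\end{pmatrix}.$$
The logarithm makes $h$ tend to infinity as $\eps\to0$, even when $\lambda_{a,b}=0$. Our random lattice is $x_\eps\Z^n$, where
$$x_\eps=w\,g\,t_h\,u_X.$$
Here $w$, $g$ and $X$ are independent, $w$ is uniform in $W_\eps$, $g$ has law $m$, and $X$ is uniform among the real $e\times f$ matrices modulo integer matrices.

We use the equidistribution of expanding horospheres \cite[Proposition 2.2.1]{KM}: for every $\psi\in C_c(G/\Gamma)$,
\begin{equation}\label{eq_equi}
\E\,\psi(t_hu_X\Gamma)\longrightarrow\int_{G/\Gamma}\psi\qquad\text{as }h\to+\infty.
\end{equation}

\begin{prop}\label{prop_density}
As $\eps\to0$, the law of $x_\eps\Gamma$ converges weakly to the invariant probability measure on $G/\Gamma$. It has a density $F_\eps$, and there is a constant $K_2\geq1$ such that
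$$F_\eps(x\Gamma)\ll h^{-n}\eps^{-ab}\,N_{a,b}(x;K_2h,K_2\eps).$$
\end{prop}

\begin{proof}
The element $wg$ stays in a fixed compact set. The translates of $\psi$ by the elements of this set form a compact family for the supremum norm, so \eqref{eq_equi} holds uniformly for them. This proves the convergence.

The density of $wg$ is $\phi(y)=m(W_\eps y)/|W_\eps|\ll\eps^{-ab}$. If $\phi(y)\neq0$, then $y$ lies in a fixed compact set, and $\omega_a(A_0,yB)\ll\eps$ by \eqref{eq_lip}. Let $\Gamma_0$ be the group of the $u_X$ with $X$ integral. Unfolding gives
$$F_\eps(x\Gamma)=\sum_{\gamma\in\Gamma/\Gamma_0}\int_{\R^{ef}}\phi(x\gamma u_Xt_h^{-1})\,dX=h^{-n}\sum_{\gamma\in\Gamma/\Gamma_0}\int_{\R^{ef}}\phi(x\gamma t_h^{-1}u_X)\,dX,$$
because conjugation by $t_h$ multiplies $X$ by $h^{1/e+1/f}$. In each integral on the right, $X$ is confined to a set of bounded diameter. So each integral is $O(\eps^{-ab})$.

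If $\gamma$ contributes, then $x\gamma=yt_hu_{X}$ for some $X$ and some $y$ with $\phi(y)\neq0$. The subspace $C=\gamma B$ then satisfies $xC=yB$ and $H_x(C)\ll h$. It is therefore counted by $N_{a,b}(x;K_2h,K_2\eps)$ for a suitable $K_2$.

Finally, suppose that $\gamma_1$ and $\gamma_2$ contribute and give the same $C$. Then $\gamma_1^{-1}\gamma_2$ is an integral block triangular matrix. It has the same diagonal blocks as the bounded matrix $y_1^{-1}y_2$. So each $C$ comes from $O(1)$ cosets modulo $\Gamma_0$.
\end{proof}

The rest of the section is devoted to the main estimate of the paper.

\begin{prop}\label{prop_moment}
For all $(a',b')\in\VV$, $Q>0$, $0<\eta\leq1$ and $0<\eps\leq\frac13$,
$$\E\big(N_{a',b'}(x_\eps;Q,\eta)^{1/n}\big)\ll Q\,\eta^{\lambda_{a',b'}}\big(\log(3/\eta)\big)^{n+1}.$$
\end{prop}

\subsection{Reductions}\label{subsect_reduc}

Write $e'=e(a',b')$ and $f'=f(a',b')$. We make three reductions.

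First, we may assume that $e+e'\leq n$. Indeed, by \eqref{eq_dual}, the number $N_{a',b'}(x;Q,\eta)$ defined from $A_0$ equals the number $N_{b',a'}(x^*;Q,\eta)$ defined from $A_0^\perp$. After exchanging the two blocks of coordinates, $x_\eps^*$ is a random element of the same kind as $x_\eps$. It is built from $A_0^\perp$, $B^\perp$, the index $(b,a)$ and the transpose of $\lambda$, with $-X^\intercal$ in place of $X$. This replaces $e+e'$ by $2n-e-e'$. Under this assumption,
$$\theta=e/f'\quad\text{satisfies}\quad 1/n\leq\theta\leq1.$$

Second, we remove $w$. Put $\eta_*=\max(\eta,\eps)$. By Jensen's inequality, \eqref{eq_smooth} and \eqref{eq_generic}, the expectation over $w$ satisfies
$$\E_w\big(N_{a',b'}(x_\eps;Q,\eta)^{1/n}\big)\ll(\eta/\eta_*)^{\lambda_{a',b'}}\,N_{a',b'}(gt_hu_X;K_1Q,K_1\eta_*)^{1/n}.$$
The counting function is constant in $\eta$ for $\eta\geq1$. So it is enough to prove the estimate for $gt_hu_X$ in place of $x_\eps$, and for $\eps\leq\eta\leq1$.

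Third, $g$ has the same law as $gk$, where $k=(k_1,k_2)$ is independent and uniform in $\SO(e)\times\SO(f)$. We condition on $g$, and put $A=g^{-1}A_0$ and $z=kt_hu_X$. By \eqref{eq_compact}, it is enough to prove the estimate, uniformly in $g$ and for $\eps\leq\eta\leq1$, for the random variable
$$N=\#\{C\in\RR_n(e'):H_z(C)\leq Q,\ \omega_{a'}(A,zC)\leq\eta\}.$$

The space $A_1=A\cap B$ has dimension $a$. Since the support of $m$ is compact in $\MM$, we have $\omega_{a+1}(A,B)\gg1$. Hence $\dist(v,A)\gg\dist(v,A_1)$ for $v\in B$, and \eqref{eq_minmax} gives
\begin{equation}\label{eq_A1}
\omega_i(A,V)\gg\omega_i(A_1,V)\qquad\text{for all }V\subset B\text{ and all }i.
\end{equation}

\subsection{Subspaces having a given intersection with \texorpdfstring{$B$}{B}}

Fix $p\in\llbracket0,\min(e,e')\rrbracket$, and put $r=e-p$ and $s=e'-p$. Then $s\leq f$ and $n-p=r+f=s+f'$. For a subspace $V\subset B$ of dimension $p$, let $\Phi(V)$ be the probability that $\omega_{a'}(A,C)\leq\eta$, when $C$ is uniform among the real $e'$-dimensional subspaces containing $V$. For a rational subspace $V_0\subset B$ of dimension $p$, let $N(V_0)$ be the contribution to $N$ of those $C$ with $C\cap B=V_0$.

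The next lemma uses the averaging argument of the Minkowski--Hlawka theorem.

\begin{lem}\label{lem_mean}
We have $N(V_0)=0$ unless $H(V_0)\leq Qh$. Moreover,
$$\E\big(N(V_0)\mid k_1\big)\ll Q^{n-p}\big(h^{p/e}H(V_0)\big)^{-f'}\,\Phi(k_1V_0).$$
\end{lem}

\begin{proof}
Put $\alpha=h^{1/e}$ and $\beta=h^{-1/f}$. Let $V_1$ be the orthogonal complement of $V_0$ in $B$, and let $\Lambda_1=p_{V_1}(\Z^e)$. This lattice has rank $r$ and covolume $1/H(V_0)$.

Let $C\in\RR_n(e')$ satisfy $C\cap B=V_0$. The projection of $C\cap\Z^n$ onto $B^\perp$ is a subgroup $\Lambda\subset\Z^f$ of rank $s$. Write $F=\Span(\Lambda)$. Then $C=V_0\oplus\gr(T_0)$ for a linear map $T_0:F\to V_1$ with $T_0\Lambda\subset\Lambda_1$. The pair $(\Lambda,T_0)$ determines $C$. We have
$$t_hu_XC=V_0\oplus\gr(T),\qquad\text{where }T=\frac\alpha\beta\big(T_0+p_{V_1}X|_F\big),$$
and
$$H_z(C)=\alpha^pH(V_0)\cdot\beta^s\det\Lambda\cdot J(T).$$
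In particular $H_z(C)\geq H(V_0)/h$, which proves the first assertion.

The lattice $\Hom(\Lambda,\Lambda_1)$ has covolume $(\det\Lambda)^{-r}H(V_0)^{-s}$ in $\Hom(F,V_1)$. The map $X\mapsto p_{V_1}X|_F$ is onto, and it sends integer matrices into this lattice. So the image of $X$ is uniform in the quotient torus. For every measurable function $\varphi\geq0$ it follows that
$$\E_X\sum_{T_0\in\Hom(\Lambda,\Lambda_1)}\varphi(T)=(\beta/\alpha)^{rs}(\det\Lambda)^rH(V_0)^s\int\varphi(T)\,dT.$$
Now apply $k$ and average over $k_2$. This replaces $F$ by a uniform $s$-dimensional subspace of $B^\perp$, whatever $\Lambda$ is. Put $Y=Q/(\alpha^p\beta^sH(V_0))$. Summing over $\Lambda$, we get
$$\E\big(N(V_0)\mid k_1\big)\leq(\beta/\alpha)^{rs}H(V_0)^s\iint\ \sum_{\det\Lambda\leq Y/J(T)}(\det\Lambda)^r\,dT\,dF.$$
The integral is over those $F\subset B^\perp$ and $T:F\to k_1V_1$ for which $\omega_{a'}(A,k_1V_0\oplus\gr T)\leq\eta$.

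By Lemma~\ref{lem_count}, the inner sum is $O((Y/J(T))^{r+f})$. By Lemma~\ref{lem_graph}, the integral is then $O(Y^{n-p}\Phi(k_1V_0))$. Finally, the relation $\alpha^e\beta^f=1$ gives
$$(\beta/\alpha)^{rs}H(V_0)^sY^{n-p}=Q^{n-p}(\alpha^pH(V_0))^{-f'},$$
which completes the proof.
\end{proof}

The inequalities \eqref{D} and \eqref{U} enter through the next lemma.

\begin{lem}\label{lem_phi}
Let $V$ be a uniform $p$-dimensional subspace of $B$, and put $\chi=\theta(n-p)\lambda_{a',b'}-p\lambda_{a,b}$. Then
$$\E\big(\Phi(V)^\theta\big)\ll\eta^\chi\big(\log(3/\eta)\big)^n.$$
\end{lem}

\begin{proof}
\textbullet\ \underline{First case: $a'<a-r$.} Since $e'=e-r+s$, we have $b-s-b'=a-r-a'>0$. By \eqref{D} and \eqref{U}, the family $\lambda$ is non-decreasing in each index, and
$$e\lambda_{a-r,b}\leq p\lambda_{a,b},\qquad(n-p)\lambda_{a',b'}\leq(n-p)\lambda_{a-r,b-s}\leq f'\lambda_{a-r,b}.$$
Hence $\chi\leq0$, and the bound $\Phi\leq1$ is enough.

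\medskip
\noindent\textbullet\ \underline{Second case: $a'\geq a-r$.} Put
$$i_0=\max(0,a-r,a'-s)\leq a',\qquad i_1=\min(a,p,a'),\qquad\tau_i=\omega_i(A_1,V).$$
We have $\tau_i=0$ for $i\leq a-r$, and $\tau_i=1$ for $i_1<i\leq a'$. If $\Phi(V)\neq0$, then $\tau_{a'-s}\ll\eta$ by \eqref{eq_interlace} and \eqref{eq_A1}, and so $\tau_{i_0}\ll\eta$. When $i_0>i_1$, this shows that $\Phi$ vanishes unless $\eta\gg1$, and the lemma is clear. We now assume $i_0\leq i_1$.

For $1\leq i\leq a'$, let $\delta_i$ be the least power of $2$ that is at least $\max(\eta,\tau_i)$. The tuple $(\delta_i)$ takes $O((\log(3/\eta))^n)$ values. By Lemma~\ref{lem_up}, \eqref{eq_A1} and Lemma~\ref{lem_down}, each value contributes to $\E(\Phi(V)^\theta)$ at most a constant times
\begin{equation}\label{eq_dyadic}
\prod_{i=1}^{i_1}\delta_i^{\kappa(i)-\kappa(i-1)}\prod_{i=1}^{a'}(\eta/\delta_i)^{\theta b'}.
\end{equation}
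Here $\delta_i=1$ for $i>i_1$. If the contribution is not zero, we may also replace $\delta_1,\ldots,\delta_{i_0}$ by $\eta$, losing a constant factor. The logarithm of \eqref{eq_dyadic} is then an affine function on the simplex
$$\log\eta\leq\log\delta_{i_0+1}\leq\cdots\leq\log\delta_{i_1}\leq0.$$
It is largest at a vertex. At a vertex, the first $i$ entries of the tuple equal $\eta$ and the others equal $1$, for some $i\in\llbracket i_0,i_1\rrbracket$. The value of \eqref{eq_dyadic} there is $\eta^{\kappa(i)+\theta b'(a'-i)}$.

Put $j=c+i-p$. Then $j\leq c$ and $e(i,j)=p$. Moreover $j-b=i+r-a\geq0$ and $j-b'=i+s-a'\geq0$. We can therefore apply \eqref{D} from $(a,b)$ to $(i,j)$, and \eqref{U} from $(i,j)$ to $(a',b')$:
$$e\lambda_{i,j}\leq p\lambda_{a,b}+\kappa(i),\qquad(n-p)\lambda_{a',b'}\leq f'\lambda_{i,j}+b'(a'-i).$$
Multiply the second inequality by $\theta=e/f'$ and add the first. This gives $\chi\leq\kappa(i)+\theta b'(a'-i)$, as required.
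\end{proof}

\subsection{Proof of Proposition~\ref{prop_moment}}

Put
$$L=\log(3/\eta),\qquad Z=Q\eta^{\lambda_{a',b'}},\qquad Z_0=h\eta^{\lambda_{a,b}}.$$
Since $\eta\geq\eps$, we have $Z_0\geq1$. As $\theta\leq1$, we have $N^\theta\leq\sum_{V_0}N(V_0)^\theta$. Apply Jensen's inequality conditionally on $k_1$, and then Lemmas~\ref{lem_mean} and~\ref{lem_phi}. Using $\theta f'=e$, we find
$$\E(N^\theta)\ll L^n\sum_{p=0}^{\min(e,e')}Z^{\theta(n-p)}Z_0^{-p}S_p,\qquad\text{where }S_p=\sum_{\substack{\dim V_0=p\\H(V_0)\leq Qh}}H(V_0)^{-e}.$$
Clearly $S_0\leq1$. For $p\geq1$, Lemma~\ref{lem_count} gives
$$S_p\ll\log(2+Qh)\ll L+\log Z_0+\log\max(1,Z).$$
Thus $Z_0^{-p}S_p\ll L\max(1,Z)^{\theta p}$ for every $p$.

If $Z\geq1$, we obtain $\E(N^\theta)\ll L^{n+1}Z^{\theta n}$. Since $n\theta\geq1$, Jensen's inequality gives
$$\E(N^{1/n})\leq\big(\E(N^\theta)\big)^{1/(n\theta)}\ll L^{n+1}Z.$$
If $Z\leq1$, we use $\theta(n-p)\geq\theta f'=e\geq1$. As $N$ is an integer, we get $\E(N^{1/n})\leq\E(N^\theta)\ll L^{n+1}Z$. By the reductions of section~\ref{subsect_reduc}, the proposition follows.\qed

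\section{Proof of Theorem~\ref{theo_main}}\label{sect_main}

Let $\Omega\subset W_{1/2}$ be an open ball about the identity, small enough to inject into $G/\Gamma$. We regard the densities $F_\eps$ as functions on $G$. For $x\in\Omega$, put $A_x=x^{-1}A_0$. Then $\omega_i(A_x,C)\asymp\omega_i(A_0,xC)$ and $H(C)\asymp H_x(C)$. Set
$$\Delta=\max_{(a,b)\in\VV}(ab-n\lambda_{a,b})\in[0,dc],\qquad\Omega(\lambda)=\{x\in\Omega:A_x\in\II,\ \lambda(A_x)=\lambda\}.$$
We shall prove that
\begin{equation}\label{eq_dimG}
\dim_H\Omega(\lambda)=D-\Delta.
\end{equation}

This implies the theorem. Indeed $D>dc$, so $\Omega(\lambda)$ is not empty. The map $x\mapsto A_x$ is a submersion from $\Omega$ onto a neighbourhood of $A_0$ in the Grassmannian. In local coordinates, the preimage of a set is its product with a cube of dimension $D-dc$. Taking this product adds $D-dc$ to the Hausdorff dimension \cite[Chapter 7]{Falconer}. So the image of $\Omega(\lambda)$ has dimension $dc-\Delta$. Finally, $A_0$ is arbitrary and $\Omega$ may be taken as small as we wish.

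\subsection{Upper bound on the dimension}

Apply \eqref{eq_smooth} at the identity with $\rho=1$. With Lemma~\ref{lem_count}, this gives
\begin{equation}\label{eq_haar}
\int_{W_1}N_{a,b}(x;Q,\eta)\,dx\ll Q^n\eta^{ab}.
\end{equation}
Let $(a,b)\in\VV$ and $\ell>\lambda_{a,b}$. By \eqref{eq_system}, each point of $\Omega(\lambda)$ belongs to the set $\{x\in\Omega:N_{a,b}(x;\eta^{-\ell},\eta)\geq1\}$ for infinitely many values $\eta=2^{-k}$. On the $\eta$-neighbourhood of this set we have $N_{a,b}(x;K_1\eta^{-\ell},K_1\eta)\geq1$. By \eqref{eq_haar}, this neighbourhood has measure $O(\eta^{ab-n\ell})$. So the set can be covered by $O(\eta^{ab-n\ell-D})$ balls of radius $2\eta$. Hence $\dim_H\Omega(\lambda)\leq D-ab+n\ell$, which gives the upper bound in \eqref{eq_dimG}.

\subsection{Conditions that prescribe the exponents}

For $k\geq1$, let $O_k$ be the set of $x\in\Omega$ such that
$$N_{a,b}\big(x;\,2^{k\lambda_{a,b}}k^{-n-3},\,2^{-k}\big)=0\qquad\text{for all }(a,b)\in\VV.$$
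This set is open, since only finitely many subspaces $C$ are involved. By \eqref{eq_haar} and \eqref{eq_generic}, we have $|\Omega\setminus O_k|\ll k^{-2}$. By Proposition~\ref{prop_moment} and Markov's inequality, we also have
\begin{equation}\label{eq_tail}
\int_{\Omega\setminus O_k}F_\eps\ll k^{-2}.
\end{equation}
This holds uniformly in $\eps$, whichever index $(a,b)$ is used to define $F_\eps$.

The condition $A_x\in\II$ removes countably many closed sets from $\Omega$, and they are null by Lemma~\ref{lem_tube}. We can therefore fix $k_0$ such that
$$E=\{x\in\Omega:A_x\in\II\}\cap\bigcap_{k\geq k_0}O_k$$
has positive measure. The set $E$ is a countable intersection of open sets. By \eqref{eq_system}, every $x\in E$ satisfies $\lambda_{a,b}(A_x)\geq\lambda_{a,b}$ for all $(a,b)$.

For $(a,b)\in\VV$ and $j\geq1$, let $S_{a,b,j}$ be the set of $x\in\Omega$ for which there are $\eta\in(0,1/j)$ and $C\in\RR_n(e(a,b))$ with
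$$H(C)<\eta^{-\lambda_{a,b}-1/j},\qquad\omega_a(A_0,xC)<\eta.$$
These sets are open, and \eqref{eq_system} shows that
\begin{equation}\label{eq_inclusion}
E\cap\bigcap_{a,b,j}S_{a,b,j}\subset\Omega(\lambda).
\end{equation}

\subsection{Lower bound on the dimension}

Fix $\sigma\in(0,D-\Delta)$. The energy of a function $\varphi\geq0$ on $\Omega$ is
$$I(\varphi)=\iint\frac{\varphi(x)\varphi(y)}{\dist(x,y)^\sigma}\,dx\,dy.$$
We move a measure into the sets $S_{a,b,j}$ one after another, keeping its mass and its energy under control. Energy bounds are used in a similar way by Persson and Reeve \cite{PR} to intersect limsup sets. Here we must also remain inside $E$.

\begin{lem}\label{lem_step}
Let $U\subset\Omega$ be open, and let $\varphi\geq0$ be a bounded measurable function vanishing outside $E\cap U$. Let $S=S_{a,b,j}$ and $\delta>0$. There is a bounded measurable function $\varphi'\geq0$, vanishing outside a compact subset of $E\cap U\cap S$, such that
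$$\int\varphi'\geq\int\varphi-\delta\qquad\text{and}\qquad I(\varphi')\leq I(\varphi)+\delta.$$
\end{lem}

\begin{proof}
Let $F_\eps$ and $h$ be those attached to $(a,b)$. By Proposition~\ref{prop_density}, each $F_\eps$ is bounded on $\Omega$, and it vanishes on $\Omega\setminus S$ when $\eps$ is small. Put $M=\sup\varphi$. By \eqref{eq_tail}, there is $k_1\geq k_0$ such that
\begin{equation}\label{eq_loss1}
M\sum_{k>k_1}\int_{\Omega\setminus O_k}F_\eps\leq\delta/4\qquad\text{for all }\eps.
\end{equation}
The function $\varphi$ vanishes outside the open set $U'=U\cap O_{k_0}\cap\cdots\cap O_{k_1}$. We approximate it in $L^1$ by a function $\psi\in C_c(U')$ with $0\leq\psi\leq M$. Since $\sigma<D$, the integral $\int_\Omega\dist(x,y)^{-\sigma}dy$ is bounded in $x$. So we can arrange that
$$\int\psi\geq\int\varphi-\delta/4\qquad\text{and}\qquad I(\psi)\leq I(\varphi)+\delta/2.$$

Next we discard the points near which $F_\eps$ is too concentrated. Put $\tau=(D-\Delta-\sigma)/2$ and $K_3=K_1K_2$. For $R\geq1$, let $\Omega_\eps$ be the set of $x\in\Omega$ such that
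$$N_{a,b}(x;K_3h,K_3\rho)\leq R^nh^n\rho^{n\lambda_{a,b}-\tau}\qquad\text{for all }\rho=2^{-k},\ k\geq0.$$
Proposition~\ref{prop_moment} and Markov's inequality give
$$\int_{\Omega\setminus\Omega_\eps}F_\eps\ll R^{-1}\sum_{k\geq0}(k+1)^{n+1}2^{-k\tau/n}.$$
We may thus fix $R$, independent of $\eps$, such that
\begin{equation}\label{eq_loss2}
M\int_{\Omega\setminus\Omega_\eps}F_\eps\leq\delta/4.
\end{equation}
Let $x\in\Omega_\eps$ and $0<\rho\leq1$, and put $\rho_*=\max(\rho,\eps)$. By Proposition~\ref{prop_density} and \eqref{eq_smooth},
\begin{equation}\label{eq_frostman}
\int_{W_\rho x}F_\eps\ll h^{-n}\rho^D\rho_*^{-ab}N_{a,b}(x;K_3h,K_3\rho_*)\ll R^n\rho^D\rho_*^{-\Delta-\tau}\leq R^n\rho^{\sigma+\tau}.
\end{equation}

Now set $\varphi_\eps=\psi F_\eps\mathbf 1_{E\cap\Omega_\eps}$. By Proposition~\ref{prop_density}, the measures $\psi F_\eps\,dx$ converge weakly to $\psi\,dx$. Together with \eqref{eq_loss1} and \eqref{eq_loss2}, this gives
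$$\liminf_{\eps\to0}\int\varphi_\eps\geq\int\varphi-3\delta/4.$$
Let $0<\rho_0\leq1$. Summing \eqref{eq_frostman} over dyadic radii, we see that the pairs at distance at most $\rho_0$ contribute $O_\tau(M^2R^n\rho_0^\tau)$ to $I(\varphi_\eps)$. The other pairs contribute at most
$$\iint\max(\dist(x,y),\rho_0)^{-\sigma}\,\psi(x)F_\eps(x)\,\psi(y)F_\eps(y)\,dx\,dy.$$
This kernel is continuous, so as $\eps\to0$ the integral tends to a limit that is at most $I(\psi)$. Letting $\rho_0$ tend to $0$, we get $\limsup_{\eps\to0}I(\varphi_\eps)\leq I(\psi)$.

Take $\eps$ small. By inner regularity, we may let $\varphi'$ be the restriction of $\varphi_\eps$ to a large enough compact subset of $E\cap U\cap S$.
\end{proof}

List the sets $S_{a,b,j}$ as $S^{(1)},S^{(2)},\ldots$, and write $E=\bigcap_{i\geq1}E_i$ with each $E_i$ open. Start from $\varphi_0=\mathbf 1_E$ and $U_0=\Omega$. Suppose that $\varphi_{i-1}$ vanishes outside $E\cap U_{i-1}$. Lemma~\ref{lem_step}, with $\delta=2^{-i-1}|E|$, gives a function $\varphi_i$ vanishing outside a compact subset of $E\cap U_{i-1}\cap S^{(i)}$. Choose an open neighbourhood $U_i$ of this compact set such that
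$$\overline{U_i}\subset U_{i-1}\cap S^{(i)}\cap E_i.$$

The integrals $\int\varphi_i$ are at least $|E|/2$, and the energies $I(\varphi_i)$ are bounded. Take a weak limit point of the probability measures proportional to $\varphi_i\,dx$. By lower semicontinuity it has finite $\sigma$-energy. It is carried by the compact set $\bigcap_{i\geq1}\overline{U_i}$, which lies in $\Omega(\lambda)$ by \eqref{eq_inclusion}. A set that carries a probability measure of finite $\sigma$-energy has Hausdorff dimension at least $\sigma$ \cite[Theorem 4.13]{Falconer}. Letting $\sigma$ tend to $D-\Delta$ proves \eqref{eq_dimG}, and with it Theorem~\ref{theo_main}.\qed

\section{Joint spectrum and smooth independence of the exponents}\label{sect_indep}

The hypotheses in this section are symmetric under the exchange of $(a,d)$ with $(b,c)$. To show that a family belongs to $\PP$, it is therefore enough to check \eqref{D} for $(a',b')\in\VV$.

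\subsection{Description of the spectrum}

\begin{proof}[Proof of Theorem~\ref{theo_spectrum}]
The elementary inequalities are necessary by Proposition~\ref{prop_necessary}. Suppose that they hold. By Theorem~\ref{theo_main}, it is enough to show that $\lambda\in\PP$.

For $a\geq1$, the elementary cases of \eqref{D} say that $\lambda_{a,b}/e(a,b)$ is non-decreasing in $a$, and that $(a-\lambda_{a,b})/e(a,b)$ is non-decreasing in $b$. This gives \eqref{D} when $b'=b$ and when $a'=a$.

Now let $a'<a$ and $b'>b$. If $b'=c$, then $e'=a'$, and the two cases just treated give
$$e\lambda_{a',c}\leq\frac{a'}{a}\,e\lambda_{a,c}\leq a'\lambda_{a,b}+a'(c-b).$$
If $b'<c$, then \eqref{eq_threshold} applies to $(a',b')$. Since $a'+b'\leq n$, its right-hand side equals $\min\big(\frac{a'}{n+1-b'},\frac{b'}{n+1-a'}\big)$. Moreover $e\leq n-b\leq(n+1-b')(b'-b)$. Hence $e\lambda_{a',b'}\leq a'(b'-b)$, and \eqref{D} holds.
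\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_cone}]
The stated conditions are the elementary inequalities without constant term. They are necessary by Proposition~\ref{prop_necessary}. Conversely, they give \eqref{D} for $b'=b$. They also give
$$\lambda_{a',b'}\leq\lambda_{a',c}\leq\frac{a'}{d}\lambda_{d,c}\leq\frac{a'}{n},$$
which implies \eqref{D} for $b'>b$. So $\lambda\in\PP$, and Theorem~\ref{theo_main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_planes}]
Here $\lambda_{1,2}=1/\mu_1$, $\lambda_{2,2}=1/\mu_2$, $\lambda_{2,1}=1/\mu_3$ and $\lambda_{1,1}=1/\nu$. The non-trivial elementary inequalities are the following, where $x$ stands for either $\lambda_{1,2}$ or $\lambda_{2,1}$:
$$3\lambda_{1,1}\leq2x\leq\lambda_{2,2}\leq\tfrac23(x+1),\qquad2x\leq1,\qquad2x\leq\lambda_{1,1}+1,\qquad3\lambda_{1,1}\leq1.$$
The first chain is the one in the statement. It forces $x\leq\frac12$, so it implies the other three inequalities and also $\lambda\in[0,1]^\VV$. Condition \eqref{eq_threshold} reads $\nu\geq4$. The converse assertion is therefore a case of Theorem~\ref{theo_spectrum}.

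For the direct assertion, de Saxc\'e's theorem \cite{Saxce} quoted in the introduction gives $\mu_2\geq1$. The inequalities without constant term then show that $\lambda(A)\in[0,1]^\VV$. So Proposition~\ref{prop_necessary} gives all the elementary inequalities.
\end{proof}

\subsection{Smooth independence}

\begin{lem}\label{lem_interior}
The polytope $\PP$ has non-empty interior, and it contains the point $\lambda^*=(ab/n)$.
\end{lem}

\begin{proof}
Take $\lambda_{a,b}=3^{a+b}\delta$ on $\VV$, with $\delta>0$ small. Consider \eqref{D} with $(a',b')\in\VV$ different from $(a,b)$. If $b'>b$, the inequality is strict because $\delta$ is small. If $b'=b$, it is strict because $e/e'\leq2^{a-a'}<3^{a-a'}$. So $\lambda$ is an interior point of $\PP$.

For $\lambda^*$, inequality \eqref{D} follows from the identity
$$e'ab+na'(b'-b)-ea'b'=(a-a')\,b\,(c-b')+(b'-b)\,a'\,(d-a),$$
whose right-hand side is non-negative.
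\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo_indep}]
Since $\PP$ is convex, Lemma~\ref{lem_interior} shows that every neighbourhood of $\lambda^*$ meets the interior of $\PP$. Inverting the coordinates is a homeomorphism of $(0,+\infty)^\VV$, and $\mathcal Z$ is nowhere dense. So there are interior points $\lambda$ of $\PP$, arbitrarily close to $\lambda^*$, such that $(1/\lambda_{a,b})\notin\mathcal Z$. As $\lambda$ tends to $\lambda^*$, the dimension given by Theorem~\ref{theo_main} tends to $d(n-d)$. The last assertion follows because the zero set of a submersion, or of a non-zero polynomial, is nowhere dense.
\end{proof}

\bigskip
\noindent Keywords: Diophantine approximation, rational subspaces, joint spectrum, Hausdorff dimension

\noindent MSC: Primary 11J13, Secondary 11J83, 11H60

\end{document}
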